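# Counting the mass points of the optimal Gaussian channel input via moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distribution on $[-A,A]$ that maximizes mutual information across the additive Gaussian noise channel. Smith showed in 1971 that it has a finite number $K(A)$ of atoms. The best bounds on $K(A)$ known to us have order $A\sqrt{\log A}$ from below and $A^2$ from above. We prove that $K(A)=\Theta(A^{4/3})$, as predicted by Mattingly, Transtrum, Abbott and Machta. More precisely, $\Theta(d^{4/3})$ atoms lie within distance $d$ of an endpoint, uniformly for $1\le d\le A$. The lower bound adapts the moment approach of Gribling, Laurent and Steenkamp to the separable rank, in which each atom is dominated by a moment matrix. A localizing constraint on the same moments bounds the gaps between atoms. The upper bound follows from these gap bounds and a reverse Cauchy–Schwarz inequality for determinants of Gaussians.

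## 1 Introduction

This paper concerns the distribution that solves the problem
$$\mathrm{Cap}(A):=\max\{I(X;X+Z):\ X\text{ takes values in }[-A,A]\}.\tag{1}$$
Here $Z$ is a standard Gaussian variable independent of $X$, and $I$ is mutual information, measured in nats. In information theory, $\mathrm{Cap}(A)$ is the capacity of the Gaussian channel under a peak constraint. In statistics, the maximizer is the most informative prior for a bounded normal mean that is observed once.

Smith [Smi71] proved that the maximizer is unique and has finite support. How the size of this support grows with $A$ is a long-standing question.

#### The support size

Let $K(A)$ be the number of atoms of the maximizer, and let $N_A(d)$ be the number of those lying in $[A-d,A]$. Our main result (Theorems 9 and 13) gives absolute constants $c,C>0$ such that
$$c\,d^{4/3}\le N_A(d)\le C\,d^{4/3}\qquad\text{for all }1\le d\le A.\tag{2}$$
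The maximizer is symmetric, so the case $d=A$ yields
$$K(A)=\Theta(A^{4/3}).\tag{3}$$

#### Counting atoms with moments

Our starting point is the method of Gribling, Laurent and Steenkamp [GLS21] for bounding the separable rank of a quantum state $\rho$. They encode a decomposition of $\rho$ by a sum $L$ of evaluation functionals, so that $L(1)$ is the number of terms. Each term is dominated by $\rho$ in the positive semidefinite order. This restricts the support of $L$ and forces $L(1)$ to be large.

In problem (1) no matrix $\rho$ is given, so we extract one from the optimality conditions. At distance $d$ from the endpoints, we show that the rescaled maximizer has almost the same trigonometric moments as Lebesgue measure, up to frequency of order $d^{1/3}$. Domination then bounds the weight of each atom, which gives the lower bound in (2). A localizing constraint bounds the gaps between consecutive atoms. Only this basic layer of the method is needed, and no higher level of the semidefinite hierarchy is used.

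The gap bounds also drive the upper bound. The derivative of the output density is a combination of Gaussians and their derivatives centered at the atoms. It is also orthogonal to a second family of Gaussians, whose centers follow the atoms closely. We bound the angles between the two spans in terms of the sum of the squared gaps. It follows that the atoms cannot be so crowded that some of them become almost redundant.

#### Related literature on the support size

Dytso, Yagli, Poor and Shamai [DYPS20] proved that $K(A)$ lies between $cA$ and $CA^2$, and conjectured linear growth. Their upper bound combines total positivity of the Gaussian kernel with a count of zeros of analytic functions. Wang, Barletta and Dytso [WBD25] refuted that conjecture by showing $K(A)\ge cA\sqrt{\log A}$. They prove that the output is close to uniform, and then bound how well finite Gaussian mixtures can approximate a uniform distribution. These are the strongest earlier results that we know of.

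The exponent $4/3$ comes from statistical physics. Mattingly, Transtrum, Abbott and Machta [MTAM18] observed numerically that the capacity behaves like $\frac34\log K$. Abbott and Machta [AM19] derived this law from a non-rigorous continuum approximation.

#### Related literature on the methods

Bounding the number of atoms by restricting to dominated atoms goes back to Fawzi and Parrilo [FP16]. Our weight and gap estimates are band-limited analogs of the Chebyshev–Markov–Stieltjes inequalities. Trigonometric moment matrices were used to bound the size of Gaussian mixtures by Ma, Wu and Yang [MWY24]. The proof of Proposition 6 is a weighted energy estimate in the style of Caccioppoli and Agmon. The determinantal inequalities of Section 2.3 are classical in the theory of total positivity [Kar68] and of non-intersecting paths.

#### Contents of the paper

Section 2 collects the optimality conditions and the facts on determinants that we need. Section 3 contains the moment estimate and the lower bound, and Section 4 the upper bound. In Section 5 we deduce the law of [MTAM18] and determine the entropy of the optimal input up to a bounded term.

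## 2 Preliminaries

Throughout we assume $A\ge1$. The letters $c,C$ denote positive absolute constants that may change from line to line. Constants with a subscript are fixed.

### 2.1 Notation

**Gaussians.** We set $\phi(t)=(2\pi)^{-1/2}e^{-t^2/2}$ and $\phi_x=\phi(\cdot-x)$. We will use the identity
$$e^{at}\phi(t)=e^{a^2/2}\phi(t-a).\tag{4}$$

**Band-limited functions.** The Fourier transform is $\hat f(\xi)=\int e^{-i\xi x}f(x)\,dx$. Let $\mathcal B_\omega$ be the Hilbert space of continuous real functions in $L^2(\mathbb R)$ whose Fourier transform is supported in $[-\omega,\omega]$. The space $\mathcal B_{\omega/2}$ has the reproducing kernel
$$k_x(t)=\frac{\sin(\omega(t-x)/2)}{\pi(t-x)},\qquad \|k_x\|_2^2=\frac{\omega}{2\pi}.$$
In particular, if $q\in\mathcal B_{\omega/2}$, then $q^2\in\mathcal B_\omega$ and $\|q^2\|_2\le\sqrt\omega\,\|q\|_2^2$.

**Ordered tuples.** We write $W_n=\{s\in\mathbb R^n:s_1<\dots<s_n\}$. This set is open and convex. The Euclidean norm is denoted by $|\cdot|$.

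### 2.2 The optimality conditions

**Theorem 1** (Smith [Smi71]). *Problem (1) has a unique maximizing distribution $P$, and its support is finite. For all $x\in[-A,A]$,*
$$\int\phi_x\log\frac{\phi_x}{\phi*P}\,dy\le\mathrm{Cap}(A),$$
*with equality on the support of $P$.*

By uniqueness $P$ is symmetric. Translating $X$ does not change the mutual information, so uniqueness also shows that $\pm A$ are atoms. We write the atoms as $-A=x_1<\dots<x_K=A$ and the gaps as $\ell_j=x_{j+1}-x_j$. Set $\Lambda=\sqrt{2\pi e}\,e^{\mathrm{Cap}(A)}$ and
$$\mu=\Lambda P=\sum_{j=1}^Kw_j\delta_{x_j},\qquad p=\phi*\mu,\qquad u=\phi*\log p.$$
In this normalization, Theorem 1 reads
$$u\ge0\text{ on }[-A,A],\qquad u(x_j)=0\text{ for all }j.\tag{5}$$

**Lemma 2.** *There is an absolute constant $R\ge1$ for which the following hold.*

1. *$(\log p)''\ge-1$ on $\mathbb R$.*
2. *$\mu(J)\le C$ for every interval $J$ of length $1$. Hence $p\le C$.*
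3. *$\mu([x-R,x+R])\ge\frac12$ for every $x\in[-A,A]$. Hence $\ell_j\le2R$ for all $j$, and*
$$p(y)\ge\tfrac12\phi(|y-x|+R)\qquad(x\in[-A,A],\ y\in\mathbb R).\tag{6}$$
4. *There is a point $y_0\in(A,A+R)$ with $|u'(y_0)|\ge1/R$.*

*Proof.* The function $e^{y^2/2}p(y)$ is a positive combination of exponentials, so it is log-convex. This gives (1), and therefore
$$\log p(y)\ge\log p(x_j)+(y-x_j)(\log p)'(x_j)-\tfrac12(y-x_j)^2.$$
Integrating against $\phi_{x_j}$ and using $u(x_j)=0$, we get $p(x_j)\le\sqrt e$. If an interval $J$ of length $1$ contains $x_j$, then $\phi(1)\mu(J)\le p(x_j)$. This proves (2).

By Jensen's inequality, for all real $x$,
$$e^{u(x)}\le\int(\phi*\phi)(x-t)\,d\mu(t).$$
Using (2), choose $R$ so that the range $|t-x|\ge R$ contributes at most $1/e$ to this integral, for every $x$. If $x\in[-A,A]$, the left side is at least $1$. Since $\phi*\phi\le1$, we obtain (3). Taking $x=A+R$ gives $u(A+R)\le-1$. As $u(A)=0$, the mean value theorem gives (4). ∎

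From $p\le C$ and (6) we also obtain
$$|\log p(y)|+|u(y)|\le C\big(1+(y-x)^2\big)\qquad(x\in[-A,A],\ y\in\mathbb R).\tag{7}$$

### 2.3 Totally positive kernels

Consider a kernel on $\mathbb R\times\mathbb R$. For finite sets $S,T$ of equal size, let $[S|T]$ be its minor with rows $S$ and columns $T$, both listed in increasing order. We abbreviate $T\cup\{a,b\}$ to $Tab$, always assuming that the added points lie outside $T$. The kernel is *strictly totally positive* if all its minors are positive. The kernel $e^{xy}$ has this property [Kar68].

**Lemma 3.** *Let $a<b<c<d$ and $x<x'$. For a strictly totally positive kernel and sets of the appropriate sizes,*
$$[S|Tac]\,[S|Tbd]\ge[S|Tad]\,[S|Tbc],\tag{8}$$
$$[S|Tb]\,[Sx|Tac]\ge[S|Ta]\,[Sx|Tbc],\tag{9}$$
$$[Sx|Ta]\,[Sx'|Tb]\ge[Sx|Tb]\,[Sx'|Ta].\tag{10}$$

*Proof.* In each case the left side minus the right side is a product of two minors. These products are, respectively,
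$$[S|Tab][S|Tcd],\qquad[S|Tc][Sx|Tab],\qquad[S|T][Sxx'|Tab].$$
If the added rows and columns are placed last, these are the three-term Plücker relations and Sylvester's identity. Sorting the rows and columns multiplies the three terms of each identity by the same sign. ∎

**Lemma 4.** *For $y,s\in W_n$ let $D(y,s)=\det(e^{y_is_j})$. Then $\log D(y,s)$ is concave in $y$, and*
$$|\nabla_y\log D(y,z)-\nabla_y\log D(y,s)|\le|z-s|\qquad(y,s,z\in W_n).$$

*Proof.* Apply (8) with $(a,b,c,d)=(y_i,y_i+\delta,y_l,y_l+\delta)$, where $i<l$, and let $\delta\to0$. This gives $\partial_{y_i}\partial_{y_l}\log D\ge0$ for $i\ne l$. In the same way, (10) gives $H_{ij}:=\partial_{y_i}\partial_{s_j}\log D\ge0$ for all $i,j$.

Adding $t$ to every $y_i$ multiplies $D$ by $e^{t\sum_js_j}$, and symmetrically in $s$. Hence
$$\sum_i\partial_{y_i}\log D=\sum_js_j,\qquad\sum_j\partial_{s_j}\log D=\sum_iy_i.$$
Differentiating these identities shows two things. First, the Hessian in $y$ has zero row sums. Its off-diagonal entries are nonnegative, so it is negative semidefinite. Second, $H$ is doubly stochastic, so its operator norm is at most $1$. Integrating $H$ along the segment from $s$ to $z$ finishes the proof. ∎

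Finally, we need a standard consequence of the Brascamp–Lieb inequality.

**Theorem 5** ([BL76]; see also [BoL00]). *Let $e^{-V}$ be a probability density on an open convex set, with $V\in C^2$ and $\nabla^2V\succeq I$. If $f$ is a $C^1$ function with $|\nabla f|\le M$, then the variance of $f$ under this density is at most $M^2$.*

## 3 A lower bound on the number of atoms

In this section we first determine the local moments of $\mu$. We then turn them into bounds on its weights and gaps.

### 3.1 The local moments

Fix $x_0\in[-A,A]$ with $d:=A-|x_0|\ge1$. For a constant $\gamma\in(0,\frac1{12}]$, set
$$\kappa=\gamma d^{-1/3},\qquad\omega=\tfrac12\sqrt\gamma\,d^{1/3},\qquad\chi(x)=\frac1{\cosh(\kappa(x-x_0))}.$$

**Proposition 6.** *There are absolute constants $\gamma$ and $d_0$ such that, whenever $d\ge d_0$,*
$$\Big|\int q\chi\,d\mu-\int q\chi\,dx\Big|\le e^{-\gamma d^{2/3}/10}\,\|q\|_2\qquad\text{for all }q\in\mathcal B_\omega.$$

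*Proof.* Shift coordinates so that $x_0=0$. The constraint interval becomes an interval $B\supseteq[-d,d]$. Define
$$\nu=\mu-dx,\qquad\eta=\chi\nu,\qquad h=\phi*\eta,\qquad\|f\|_*^2=\int\frac{f^2}{\chi}\,dy,\qquad\beta^2=\kappa^{-5}e^{-\kappa d/2}.$$
Note that $\kappa d=\gamma d^{2/3}$. Since $\chi(y)\le2e^{-\kappa|y|}$,
$$\int_{|y|\ge d}(1+y^4)\chi(y)\,dy\le C\beta^2.\tag{11}$$
We will show that $\|h\|_*\le C\beta$. The constants below do not depend on $\gamma$.

*Step 1: small shifts barely change $h$.* Put $h_\pm(y)=e^{\pm\kappa y/2}h(y)$, so that $\|h\|_*^2=\frac12(\|h_+\|_2^2+\|h_-\|_2^2)$. By (4), $h_\pm$ is the convolution of $e^{\kappa^2/8}\phi_{\pm\kappa/2}$ with the measure $e^{\pm\kappa x/2}\eta$. By Lemma 2(2), this measure has total variation at most $C/\kappa$. Thus
$$|\hat h_\pm(\xi)|\le C\kappa^{-1}e^{-\xi^2/2},$$
and in particular $\|h\|_*<\infty$.

Let $|a|=\kappa$. The function $e^{\pm\kappa y/2}(h(y+a)-h(y))$ has Fourier transform $(e^{ia\xi\mp\kappa a/2}-1)\hat h_\pm(\xi)$. The factor in parentheses has modulus at most $3\gamma$ for $|\xi|\le d^{1/3}$, and at most $3$ everywhere. Plancherel's theorem gives
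$$\|h(\cdot+a)-h\|_*\le3\gamma\|h\|_*+C\kappa^{-1}e^{-d^{2/3}/2}\le3\gamma\|h\|_*+C\beta.\tag{12}$$

*Step 2: $h$ is close to $\chi\cdot(p-1)$.* We have $\nu=\cosh(\kappa x)\,\eta$ and $\phi*\nu=p-1$. By (4),
$$p(y)-1=\tfrac12e^{\kappa^2/2}\big(e^{\kappa y}h(y+\kappa)+e^{-\kappa y}h(y-\kappa)\big).$$
So the function $f:=e^{-\kappa^2/2}\chi\cdot(p-1)$ is, at each point $y$, a convex combination of $h(y+\kappa)$ and $h(y-\kappa)$. By (12), $\|f-h\|_*\le6\gamma\|h\|_*+C\beta$. Since $6\gamma\le\frac12$, it follows that
$$\|h\|_*\le2\|f\|_*+C\beta,\qquad\|f-h\|_*\le12\gamma\|f\|_*+C\beta.\tag{13}$$

*Step 3: the optimality conditions.* By Fubini's theorem and (5),
$$\int h\log p\,dy=\int u\,d\eta=-\int\chi u\,dx\le\int_{\mathbb R\setminus B}\chi|u|\,dx\le C\beta^2.$$
The last inequality uses (7) and (11).

Since $p\le C$, we have $(p-1)\log p\ge c_1(p-1)^2$ everywhere, and so $\int f\log p\,dy\ge c_1\|f\|_*^2$. On $B$ we have $p\ge c$ by (6), and so $|\log p|\le C|p-1|$ there. Using (7) and (11) outside $B$, we get
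$$\Big(\int\chi\log^2p\,dy\Big)^{1/2}\le C_1\|f\|_*+C\beta.$$
Now write $f=h+(f-h)$, and apply the Cauchy–Schwarz inequality and (13):
$$c_1\|f\|_*^2\le C\beta^2+\big(12\gamma\|f\|_*+C\beta\big)\big(C_1\|f\|_*+C\beta\big).$$
Fix $\gamma$ so that $12\gamma C_1\le c_1/2$. Then $\|f\|_*\le C\beta$, and (13) gives $\|h\|_2\le\|h\|_*\le C\beta$.

*Step 4: conclusion.* We have $\hat\eta=e^{\xi^2/2}\hat h$. So for $q\in\mathcal B_\omega$,
$$\Big|\int q\,d\eta\Big|\le e^{\omega^2/2}\|h\|_2\|q\|_2\le C\kappa^{-5/2}e^{-\gamma d^{2/3}/8}\|q\|_2.$$
For large $d$ this is the claimed bound. ∎

From now on $\gamma$ is fixed. We enlarge $d_0$ when needed.

### 3.2 Domination and localizing constraints

The natural length scale at a point $x\in[-A,A]$ turns out to be
$$r(x):=(1+A-|x|)^{-1/3}.$$
To see this, consider the local moment operator on $\mathcal B_{\omega/2}$,
$$\rho=\sum_{j=1}^Kw_j\chi(x_j)\,k_{x_j}k_{x_j}^*,\qquad\text{so that }\langle q,\rho q\rangle=\int q^2\chi\,d\mu.$$
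It is a sum of $K$ positive semidefinite terms of rank one. As in [GLS21], each term satisfies the domination constraint
$$\rho-w_j\chi(x_j)\,k_{x_j}k_{x_j}^*\succeq0.\tag{14}$$

**Lemma 7.** *For all $j$ we have $w_j\le C_2\,r(x_j)$.*

*Proof.* Take $x_0=x_j$. If $d<d_0$, the claim follows from Lemma 2(2). Otherwise, apply Proposition 6 to $q^2$, where $q\in\mathcal B_{\omega/2}$:
$$\langle q,\rho q\rangle\le\big(1+\sqrt\omega\,e^{-\gamma d^{2/3}/10}\big)\|q\|_2^2\le2\|q\|_2^2.$$
Since $\chi(x_j)=1$, constraint (14) gives $w_j\|k_{x_j}\|_2^2\le2$. Hence $w_j\le4\pi/\omega$. ∎

A large gap would give a quadratic polynomial that is nonnegative on the support of $\mu$. The corresponding localizing constraint is incompatible with Proposition 6.

**Lemma 8.** *For all $j<K$ and $x\in[x_j,x_{j+1}]$ we have $\ell_j\le Cr(x)$. Consequently, for $1\le d\le A$,*
$$\sum_{j<K:\ x_j\ge A-d}\ell_j^2\le Cd^{2/3}.\tag{15}$$

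*Proof.* Since $\ell_j\le2R$, the function $r$ varies by a bounded factor on $[x_j,x_{j+1}]$. So it suffices to treat the midpoint $x_0$, and we may assume $A-|x_0|\ge d_0$. Let
$$Q(t)=(t^2-1)\Big(\frac{\sin t}t\Big)^4,\qquad q(x)=Q\big(\omega(x-x_0)/4\big).$$
Then $q\in\mathcal B_\omega$ and $\int Q=\frac\pi2-\frac{2\pi}3=-\frac\pi6$. By Proposition 6,
$$\frac\omega4\int q\chi\,d\mu=\int\frac{Q(t)}{\cosh(4\kappa t/\omega)}\,dt+O\big(\sqrt\omega\,e^{-\gamma(A-|x_0|)^{2/3}/10}\big).$$
The right side tends to $-\pi/6$ as $A-|x_0|\to\infty$, so it is negative once $d_0$ is large enough. If $\ell_j\ge8/\omega$, then $q\ge0$ at every atom, which is a contradiction. Hence $\ell_j<8/\omega\le Cr(x_0)$.

It follows that $\ell_j^2\le C\int_{x_j}^{x_{j+1}}r\,dx$. Summing over $j$ gives (15). ∎

We can now count the atoms.

**Theorem 9.** *For $1\le d\le A$ we have $N_A(d)\ge c\,d^{4/3}$.*

*Proof.* Let $L$ be the sum of the evaluation functionals at the pairs $(x_j,w_j)$ with $x_j\ge A-d$. Then $L(1)=N_A(d)$. By Lemma 7, the function $1-w/(C_2r(x))$ is nonnegative at each of these pairs. Applying $L$ to it gives
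$$N_A(d)\ge\frac1{C_2}\int_{[A-d,A]}\frac{d\mu}r\ge c\,d^{1/3}\,\mu\big([A-d,A-d/2]\big).$$
By Lemma 2(3), the last measure is at least $cd$ when $d$ exceeds an absolute constant. For smaller $d$ we use $N_A(d)\ge1$. ∎

## 4 A matching upper bound

In this section we work in the Hilbert space $\mathcal H=L^2(\mathbb R,dy/p(y))$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. By (6), $x\mapsto\phi_x$ is a smooth map from $\mathbb R$ to $\mathcal H$. For $s\in W_n$ we let $V_s$ be the span of $\phi_{s_1},\dots,\phi_{s_n}$.

### 4.1 Angles between spans of Gaussians

Put $\Phi_s(y)=\det(\phi(y_i-s_j))$ for $y,s\in W_n$. Then
$$\Phi_s(y)=(2\pi)^{-n/2}e^{-(|y|^2+|s|^2)/2}D(y,s)>0.$$
By Andréief's identity, the minors of the kernel $\langle\phi_x,\phi_{x'}\rangle$ are
$$[s|z]=\int_{W_n}\Phi_s(y)\Phi_z(y)\prod_{i=1}^np(y_i)^{-1}\,dy.\tag{16}$$
So this kernel is strictly totally positive. From now on, brackets denote its minors.

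The Cauchy–Schwarz inequality gives $[s|z]^2\le[s|s][z|z]$. The next lemma reverses it, with a loss that does not involve $n$ or the spacing of the points.

**Lemma 10.** *Let $s,z\in W_n$ and $\alpha=e^{-|s-z|^2/2}$. Then*
$$[s|z]\ge\alpha\sqrt{[s|s]\,[z|z]}.$$
*Moreover, every $v\in\mathcal H$ orthogonal to $V_s$ satisfies $\operatorname{dist}(v,V_z)\ge\alpha\|v\|$.*

*Proof.* For $t\in[0,2]$ define
$$\lambda(t)=\log\int_{W_n}\Phi_z^{\,t}\,\Phi_s^{\,2-t}\prod_ip(y_i)^{-1}\,dy.$$
Up to a constant factor, the integrand is $e^{-V}$ with
$$V(y)=|y|^2-t\log D(y,z)-(2-t)\log D(y,s)+\sum_i\log p(y_i).$$
Lemmas 2(1) and 4 give $\nabla^2V\succeq2I-I=I$.

By Lemma 4, the function $\log(\Phi_z/\Phi_s)$ has gradient of norm at most $|s-z|$. It therefore grows at most linearly, while the integrand has Gaussian decay. So we may differentiate under the integral, and $\lambda''(t)$ is the variance of $\log(\Phi_z/\Phi_s)$ under the density proportional to $e^{-V}$. Theorem 5 gives $\lambda''\le|s-z|^2$. Hence
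$$\lambda(0)+\lambda(2)-2\lambda(1)\le|s-z|^2,$$
which by (16) is the first claim.

Let $\Pi$ be the orthogonal projection onto $V_s$. The singular values of $\Pi:V_z\to V_s$ are at most $1$, and their product is $[s|z]/\sqrt{[s|s][z|z]}\ge\alpha$. So each of them is at least $\alpha$. For $g\in V_z$ and $v\perp V_s$ we obtain
$$|\langle v,g\rangle|=|\langle v,g-\Pi g\rangle|\le\sqrt{1-\alpha^2}\,\|v\|\,\|g\|.$$
This gives the second claim. ∎

Let $y_0$ be the point from Lemma 2(4). Since $[s|z]\ne0$, there is a unique vector $E_{s,z}\in\phi_{y_0}+V_z$ that is orthogonal to $V_s$.

**Lemma 11.** *Let $s,z\in W_n$.*

1. *We have $\|E_{s,z}\|\le Ce^{|s-z|^2/2}$.*
2. *Suppose $z_n<y_0$, and let $\tilde z\in W_n$ satisfy $\tilde z_i\le z_i$ for all $i$. Then $|\langle\phi_x,E_{s,z}\rangle|\le|\langle\phi_x,E_{s,\tilde z}\rangle|$ for all real $x$.*

*Proof.* We have $\operatorname{dist}(E_{s,z},V_z)\le\|\phi_{y_0}\|$, and $\|\phi_{y_0}\|\le C$ by (6) with $x=A$. So (1) follows from Lemma 10.

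For (2) we may assume that $x$ is not an entry of $s$, since otherwise both sides vanish. The Schur complement formula gives
$$|\langle\phi_x,E_{s,z}\rangle|=\frac{[sx|zy_0]}{[s|z]}.$$
Replace $z_i$ by $\tilde z_i$ for $i=1,\dots,n$ in this order. The tuple stays in $W_n$ throughout. By (9) with $(a,b,c)=(\tilde z_i,z_i,y_0)$, no replacement decreases the ratio. ∎

### 4.2 Atoms cannot be almost redundant

Set $\psi_j=\phi'(\cdot-x_j)$, so that $p'=\sum_jw_j\psi_j$. For every real $x$,
$$\langle p',\phi_x\rangle=\big(\phi*(\log p)'\big)(x)=u'(x).\tag{17}$$
By (5), $u'$ vanishes at $x_2,\dots,x_{K-1}$. By Rolle's theorem it also vanishes at some point $t_j$ in each interval $(x_j,x_{j+1})$. Put
$$n=2K-3,\qquad z=(t_1,x_2,t_2,x_3,\dots,x_{K-1},t_{K-1})\in W_n.$$
Then $p'\perp V_z$. On the other hand, $p'$ is a limit of combinations of only $2K=n+3$ Gaussians. We compare these two facts by removing three of the Gaussians.

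**Proposition 12.** *Let $\mathcal I\subseteq\{1,\dots,K\}$ have three elements, let $a=\min\mathcal I$, and let $U$ be the span of $\{\psi_j:j\notin\mathcal I\}$. Then*
$$\max_{j\in\mathcal I}\operatorname{dist}(\psi_j,U)\ge c\,e^{-4\Sigma},\qquad\text{where }\Sigma=\sum_{j=a}^{K-1}\ell_j^2.$$

*Proof.* For small $\delta>0$, let $s\in W_n$ list the points $x_j$ for all $j$, together with the points $x_j+\delta$ for $j\notin\mathcal I$. Define $\tilde z$ by $\tilde z_i=s_i$ for $i\le2a-2$ and $\tilde z_i=z_i$ otherwise.

Write $m=\lceil i/2\rceil$ and $x_{K+1}:=x_K$. We always have $z_i\in(x_m,x_{m+1}]$.

- If $i\le2a-2$, then $s_i\in\{x_m,x_m+\delta\}$, and $s_i<z_i$ for small $\delta$. So $\tilde z\in W_n$ and $\tilde z\le z$ entrywise.
- If $i>2a-2$, then $s_i\in[x_m,x_{m+2}+\delta]$, because only three points have been removed from the full list of $2K$ points.

Therefore
$$\limsup_{\delta\to0}|s-\tilde z|^2\le2\sum_{m=a}^{K-1}(x_{m+2}-x_m)^2\le8\Sigma.\tag{18}$$

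Let $\psi_j^\delta=(\phi_{x_j}-\phi_{x_j+\delta})/\delta$. Then $\psi_j^\delta\to\psi_j$ in $\mathcal H$ as $\delta\to0$, and $\psi_j^\delta\in V_s$ for $j\notin\mathcal I$. By Lemma 11(1), $\|E_{s,z}\|$ stays bounded as $\delta\to0$, with $A$ fixed. Using (17) and $p'\perp V_z$, we get
$$u'(y_0)=\langle p',E_{s,z}\rangle=\sum_{j\in\mathcal I}w_j\langle\psi_j^\delta,E_{s,z}\rangle+o(1).\tag{19}$$

Fix $j\in\mathcal I$ and $g\in U$. Let $g^\delta\in V_s$ be obtained from $g$ by replacing each $\psi_i$ with $\psi_i^\delta$. Since $\phi_{x_j}\in V_s$, Lemma 11 gives
$$|\langle\psi_j^\delta,E_{s,z}\rangle|=\frac{|\langle\phi_{x_j+\delta},E_{s,z}\rangle|}\delta\le\frac{|\langle\phi_{x_j+\delta},E_{s,\tilde z}\rangle|}\delta=|\langle\psi_j^\delta-g^\delta,E_{s,\tilde z}\rangle|\le Ce^{|s-\tilde z|^2/2}\|\psi_j^\delta-g^\delta\|.$$
Insert this in (19), let $\delta\to0$ and use (18). Since $w_j\le C$ and $|u'(y_0)|\ge1/R$, we obtain
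$$\frac1R\le Ce^{4\Sigma}\sum_{j\in\mathcal I}\operatorname{dist}(\psi_j,U).\qquad∎$$

If too many atoms were close together, interpolation would make these distances smaller than Proposition 12 allows.

**Theorem 13.** *For $1\le d\le A$ we have $N_A(d)\le C\,d^{4/3}$.*

*Proof.* The interval $[A-d,A]$ is a union of $\lceil d^{2/3}\rceil$ intervals of length at most $d^{1/3}$. It suffices to show that each such interval $J$ contains at most $Cd^{2/3}$ atoms. Suppose $J$ contains $N+3$ atoms. We may assume $N\ge e^8d^{2/3}$.

Let $\mathcal I$ index three of these atoms. Interpolate the $\mathcal H$-valued function $F(x)=\phi'(\cdot-x)$ at the other $N$ atoms, by a polynomial of degree less than $N$. The interpolant takes its values in $U$. Applying Lagrange's remainder formula to $\langle F(x),g\rangle$ for unit vectors $g$, we get
$$\operatorname{dist}(\psi_j,U)\le\frac{d^{N/3}}{N!}\,\sup_{x\in J}\|F^{(N)}(x)\|\qquad(j\in\mathcal I).$$

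For complex $\zeta$ with $|\zeta|=\sqrt m$ and real $t$,
$$|\phi(t+\zeta)|\le e^{-t^2/2+|t|\sqrt m+m/2}\le e^{-3t^2/8+5m/2}.$$
Cauchy's estimate thus gives $|\phi^{(m)}(t)|\le m!\,m^{-m/2}e^{5m/2}e^{-3t^2/8}$. Together with (6), this yields
$$\|\phi^{(m)}(\cdot-x)\|\le C\,m!\,m^{-m/2}e^{5m/2}\qquad(x\in[-A,A]).$$
Taking $m=N+1$ and using $N\ge e^8d^{2/3}$, we find
$$\operatorname{dist}(\psi_j,U)\le C\sqrt{N+1}\,\Big(\frac{e^{5/2}d^{1/3}}{\sqrt{N+1}}\Big)^N\le C\sqrt{N+1}\,e^{-3N/2}\le Ce^{-N}.$$
Proposition 12 now gives $N\le4\Sigma+C$. By (15) we have $\Sigma\le Cd^{2/3}$, and the theorem follows. ∎

Theorems 9 and 13 prove (2). By symmetry $N_A(A)\le K(A)\le2N_A(A)$, which proves (3).

## 5 Consequences for capacity and entropy

We now derive the law observed in [MTAM18], with a bounded error term. Let $H(P)$ be the Shannon entropy of the optimal input.

**Corollary 14.** *For $A\ge1$,*
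$$\mathrm{Cap}(A)=\tfrac34\log K(A)+O(1),\qquad H(P)=\tfrac43\log A+O(1).$$
*In particular, for $X$ distributed according to $P$, the conditional entropy $H(X\mid X+Z)$ equals $\frac13\log A+O(1)$.*

*Proof.* By Lemma 2, the total mass $\Lambda$ of $\mu$ lies between $cA$ and $CA$. Hence $\mathrm{Cap}(A)=\log A+O(1)$, and the first formula follows from (3).

We have $H(P)\le\log K(A)\le\frac43\log A+C$. For the reverse inequality, Lemma 7 gives $P(\{x_j\})\le Cr(x_j)/A$. So
$$H(P)\ge\tfrac43\log A-\tfrac13\int\log\frac{1+A}{1+A-|x|}\,dP(x)-C.$$
Since $P$ gives mass at most $C/A$ to each interval of length $1$, the integral is at most
$$\frac CA\sum_{m=1}^{\lfloor A\rfloor+1}\log\frac{1+A}m\le C.$$
The last claim follows from $H(X\mid X+Z)=H(P)-\mathrm{Cap}(A)$. ∎

**Remark 15.** Theorem 13 shows that the domination bound in Theorem 9 is tight up to a constant factor. We have not optimized the constants, and our arguments do not decide whether $K(A)/A^{4/3}$ converges.
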